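\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{TO}{\cite[Theorem 1.1]{O2}}
\newtheorem*{TFG}{Theorem \cite{FG}}
\newtheorem*{TA}{Theorem 1}
\newtheorem*{TB}{Theorem 2}
\newtheorem*{TC}{Theorem 3}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Sec}{\operatorname{Sec}}

\begin{document}
\title{A quantitative normal subgroup theorem for complexes that are locally affine buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}. Let $Y$ be a connected complex whose links are those of a thick irreducible affine building of dimension at least $2$ and thickness $q+1$. We prove that if every vertex of $Y$ lies on an essential loop of length at most $R$, then $Y$ is finite, with fewer than $\exp(q^{CR})$ chambers. The constant $C$ depends only on the Coxeter diagram, and no symmetry of $Y$ is assumed. This gives quantitative forms of the theorems of Margulis, Stuck--Zimmer and Fr\c{a}czyk--Gelander for all such buildings, exotic ones included. The proof is a nonlinear local-to-global argument which uses no ergodic theory.

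\section{Introduction}

Lattices of higher rank have two kinds of rigidity. The first is known to follow from the geometry of links. Our aim is to derive the second from the links as well.

\subsection{Rigidity regarding spectral gaps}

The criteria of \cite{BS}, \cite{Zuk} and \cite{O1} deduce property (T) from the eigenvalues of the links of a complex. The main examples in \cite{O1} are \emph{geometries that are almost buildings} (GABs) of affine type. These are finite complexes whose links are generalized polygons. Their universal covers are affine buildings, which may be exotic, so that no algebraic group is available. With Kassabov's theorem on angles between subspaces \cite{K} and a computation from \cite{GRO}, the method now covers every irreducible affine type.

\begin{TO}
A locally compact unimodular group acting properly and cocompactly on a thick irreducible affine building of dimension at least $2$ has property (T).
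\end{TO}

The resulting spectral gap is explicit. It is shared by all complexes with the given links.

\subsection{Rigidity regarding normal subgroups and injectivity radius}

Margulis' normal subgroup theorem \cite{Mar} says that a noncentral normal subgroup of a lattice in a simple group of higher rank has finite index. This does not follow from property (T), since infinite hyperbolic Kazhdan groups have many infinite quotients. Stuck and Zimmer \cite{SZ} extended it to stabilizers of probability preserving actions. It follows that quotients of large finite volume have large injectivity radius at most points (see \cite{7s}, and \cite{GL} for non-archimedean fields). The strongest statement of this kind is due to Fr\c{a}czyk and Gelander.

\begin{TFG}
Let $G$ be a connected center-free simple Lie group of real rank at least $2$ with symmetric space $G/K$. If $\Gamma<G$ is discrete and has infinite covolume, then $\Gamma\backslash G/K$ contains embedded balls of every radius.
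\end{TFG}

Its proof rests on the structure theorem of Nevo and Zimmer \cite{NZ} for stationary measures. For real Lie groups, Gekhtman, Machado, Solan and Yifrach \cite{GMSY1}, \cite{GMSY2} recently obtained quantitative versions of these results. For cocompact lattices on exotic buildings, the normal subgroup theorem was proved by Bader, Furman and L\'ecureux \cite{BFL} in type $\widetilde{A}_2$, and by L\'ecureux and Witzel \cite{LW} in dimension $2$ in general.

\subsection{New local bounds}

Let $W$ be an irreducible affine Coxeter group acting on a Euclidean space of dimension $n\geq2$. \emph{Throughout, $C$ and $\kappa$ denote positive constants that depend only on $W$ and may change from line to line.} Let $X$ be a thick locally finite building of type $W$, and let $q+1$ be the largest number of chambers on a panel. For a group $\Gamma$ of type-preserving automorphisms with finite stabilizers, put
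$$\vol(\Gamma\backslash X)=\sum_{c}\frac1{|\Gamma_c|}\in(0,\infty],$$
where $c$ runs over representatives of the orbits of chambers. We fix one type of special vertices and reserve the word \emph{special} for that type. A special vertex $x$ is \emph{$R$-thin} if $d(x,\gamma x)\leq R$ for some $\gamma\in\Gamma$ of infinite order. For a free action, this means that an essential loop of length at most $R$ is based at the image of $x$.

\begin{TA}
Let $R\geq1$ be an integer. Let $\Gamma$ be a group of type-preserving automorphisms of $X$ whose chamber stabilizers have order at most $q^R$. Assume that
$$\exp(q^{CR})\leq\vol(\Gamma\backslash X)\leq\infty .$$
Then:
\begin{enumerate}
\item Every ball of radius $q^{CR}$ in $X$ contains a special vertex which is not $R$-thin.
\item If the volume is finite, the chambers whose special vertex is $R$-thin make up a proportion at most $q^{-R}$ of it.
\end{enumerate}
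\end{TA}

The group $\Gamma$ need not lie in a lattice, and $X$ need not admit one. By Tits' local characterization of buildings \cite{Tits}, for free actions this is a theorem about all complexes with prescribed links. It says that an infinite such complex has a point of injectivity radius at least $\kappa\log_qr$ in every ball of large radius $r$. A large finite one, with $N$ chambers, has injectivity radius at least $\kappa\log_q\log N$ at most points.

\begin{TB}
Let $\Lambda$ be a discrete cocompact group of type-preserving automorphisms of $X$. There is a number $R_\Lambda$ with the following property. Let $\gamma\in\Lambda$ have infinite order and translation length $|\gamma|$, and let $R\geq|\gamma|+R_\Lambda$ be an integer. Then:
\begin{enumerate}
\item The normal closure of $\gamma$ has index at most $\exp(q^{CR})$ in $\Lambda$.
\item In a transitive action of $\Lambda$ on a finite set of $m\geq\exp(q^{CR})$ points, $\gamma$ fixes at most $q^{R_\Lambda-R}m$ points.
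\end{enumerate}
\end{TB}

We do not claim that the double exponential is optimal. Congruence quotients suggest a single exponential, which our method does not reach.

Both theorems come from a finite substitute for the Nevo--Zimmer theorem. Given a chamber $z$ and $T\geq1$, Definition \ref{def:mu} provides a probability measure $\mu_z$ on special vertices, spread at distance about $T$ from $z$. For a special vertex $x$, let $\pr_x(z)$ be the chamber at $x$ nearest to $z$. The next theorem says that one edge of this chamber can almost always be guessed from the image of $x$ in $\Gamma\backslash X$.

\begin{TC}
Let $\Gamma$ be type-preserving with finite stabilizers. Let $z$ be a chamber, $T\geq1$, and $\vol(\Gamma\backslash X)\geq q^{CT^2}$. There is a $\Gamma$-invariant set $\mathcal E$ of chambers such that:
\begin{enumerate}
\item For every special vertex $x$, the chambers at $x$ which are not in $\mathcal E$ contain a common edge at $x$.
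\item $\mu_z\{x:\pr_x(z)\in\mathcal E\}\leq q^CT^{-1/4}$.
\end{enumerate}
\end{TC}

The proof has the shape of Garland's method. A global quantity is written as a sum of nonnegative terms, one for each link, and each term is studied in its finite link. Here the quantity is the loss of a convex potential along walls. A link in which little is lost is either almost uniformly charged or almost concentrated on an edge. The spectral gap is used once, to show that the first case is rare.

The plan of passing from a Nevo--Zimmer dichotomy to the injectivity radius is that of \cite{FG}, and the use of almost stationary measures to get rates appears in \cite{GMSY1}, \cite{GMSY2}. Perspectivities replace the missing algebraic group, as they do in \cite{BCL}. The vanishing of our local term is a finite analogue of the product structure of conditional measures in \cite{EK}.

\medskip
\textbf{Structure of the paper.} Section 2 fixes notation and collects known facts. Section 3 contains the analysis of links and the proof of Theorem 3. Section 4 deduces Theorems 1 and 2. Section 5 gives examples.

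\section{Framework}

Our references are \cite{AB} for buildings and \cite{BH} for CAT(0) spaces.

\subsection{General settings}

\begin{enumerate}
\item We realize $W$ as the affine Weyl group of a reduced irreducible root system, acting on $E=\mathbb R^n$. The simple roots are $\alpha_s$, $s\in S_0$, and the highest root is $\theta$. Put
$$E^+=\{\alpha_s\geq0\text{ for all }s\in S_0\},\qquad a_0=E^+\cap\{\theta\leq1\}.$$
The Coxeter generators are $S=S_0\cup\{s_0\}$, where $s_0$ is the reflection in $\{\theta=1\}$, and $m_{st}$ is the order of $st$. Let $w_0$ be the longest element of $W_0=\langle S_0\rangle$. Put $L=\ell(w_0)$ and $s^*=w_0sw_0$.

\item $X$ carries its CAT(0) metric $d$, its complete system of apartments and its Weyl distance $\delta$. A \emph{chart} is a type-preserving isometry $\iota$ of $E$ onto an apartment, so that $\delta(\iota(wa_0),\iota(w'a_0))=w^{-1}w'$. We regard panels as sets of chambers. If $\ell(uv)=\ell(u)+\ell(v)$, then $\delta(a,c)=uv$ if and only if there is a chamber $b$ with $\delta(a,b)=u$ and $\delta(b,c)=v$, and this $b$ is unique.

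\item The special vertices are those of the type of $0\in E$. The chambers containing a special vertex $x$ form a finite building $X_x$ of type $W_0$, the link of $x$. Opposite chambers of $X_x$ have no common edge at $x$.

\item Since $X$ is thick and all $m_{st}$ are finite, $X$ is regular \cite{Par}. That is, every $s$-panel has $q_s+1$ chambers, and the number $q_w$ of chambers at Weyl distance $w$ from a given one depends only on $w$. Moreover,
\begin{equation}\label{eq:reg}
\#\{b:\delta(c,b)=u,\ \delta(c',b)=v\}\text{ depends only on }u,\ v,\ \delta(c,c').
\end{equation}
Put $q_{\min}=\min_sq_s\geq2$. In a finite thick generalized $3$-, $4$- or $6$-gon, each parameter is at most the cube of the other \cite[Section 1.7]{VM}. As the diagram is connected, $q\leq q_{\min}^C$.

\item For a $\Gamma$-invariant function $f$ on a $\Gamma$-set with finite stabilizers, write $\int_af(a)=\sum_a f(a)/|\Gamma_a|$, the sum running over orbit representatives. As in \cite[Lemma 1.3]{BS}, every invariant function $f\geq0$ of two variables satisfies
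\begin{equation}\label{eq:swap}
\int_a\sum_bf(a,b)=\int_b\sum_af(a,b).
\end{equation}

\item For a $\Gamma$-invariant function $\phi$ on chambers, put
$$\|\phi\|=\int_c|\phi(c)|,\qquad T_w\phi(c)=\frac1{q_w}\sum_{\delta(b,c)=w}\phi(b).$$
By \eqref{eq:swap}, $T_w$ is a contraction which preserves the norm of nonnegative functions. We have $T_{uv}=T_vT_u$ whenever $\ell(uv)=\ell(u)+\ell(v)$.
\end{enumerate}

\subsection{Translations}

Let $W^0$ be the set of shortest representatives of the cosets $wW_0$. A chamber $c\in X_x$ equals $\pr_x(z)$ exactly when $\delta(z,c)\in W^0$. For $\lambda\in E^+$ in the coroot lattice, let $\tau_\lambda\in W$ be the translation by $-\lambda$.

\begin{lemma}\label{lem:trans}
\begin{enumerate}
\item If $w\in W^0$, then $w\tau_\lambda\in W^0$ and $\ell(w\tau_\lambda)=\ell(w)+\ell(\tau_\lambda)$.
\item Suppose that $\alpha_s(\lambda)=0$ and $\alpha_t(\lambda)>0$ for all $t\in S_0\setminus\{s\}$. Then $\tau_\lambda=(sw_0)v$, where the lengths add, $s^*v=vs$ and $\ell(s^*v)=\ell(v)+1$.
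\item For $\tau=\tau_{\theta^\vee}$ we have $\tau=s_\theta s_0$ and $\tau w_0=w_0\tau^{-1}$. The lengths add in all three products.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $w\in W^0$ if and only if $w^{-1}a_0\subset E^+$. In that case $\ell(w)=\sum_{\alpha>0}\lfloor\alpha(p)\rfloor$ for $p$ interior to $w^{-1}a_0$. Now use $(w\tau_\lambda)^{-1}a_0=w^{-1}a_0+\lambda$.

(2) The walls separating $a_0$ from $sw_0a_0$ are the walls $\{\alpha=0\}$ with $\alpha>0$, $\alpha\neq\alpha_s$. All of them separate $a_0$ from $a_0-\lambda$, so the lengths add. The translation commutes with $s$, which gives $s^*v=vs$. The wall $\{\alpha_s=0\}$ does not separate $a_0$ from $a_0-\lambda$. Hence $s\tau_\lambda=(sw_0)(s^*v)$ has length $\ell(\tau_\lambda)+1$, and so $\ell(s^*v)>\ell(v)$.

(3) We have $s_0(p)=s_\theta(p)+\theta^\vee$ and $w_0\theta^\vee=-\theta^\vee$, which give the two identities. The lengths add because $s_\theta\in W_0$, $s_0\notin W_0$ and $\tau\in W^0$.
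\end{proof}

\subsection{Parallel panels}

Let $s,s'\in S$ and $v\in W$ satisfy $sv=vs'$ and $\ell(sv)=\ell(v)+1$. An $s$-panel $\sigma$ and an $s'$-panel $\eta$ are \emph{$v$-parallel} if $\delta(b,c)=v$ for some $b\in\sigma$ and $c\in\eta$. The relation $\delta=v$ is then the graph of a bijection $\pi:\sigma\to\eta$. Each panel is $v$-parallel to exactly $q_v$ panels, and
\begin{equation}\label{eq:par}
(T_v\phi)|_\eta=\frac1{q_v}\sum_{\sigma}\pi(\phi|_\sigma),
\end{equation}
where $\sigma$ runs over the panels $v$-parallel to $\eta$. For $s\in S_0$ and $v=sw_0$, parallel panels are opposite panels in the link of a special vertex, and $\pi$ is the usual perspectivity.

\begin{lemma}\label{lem:opp}
Let $b,c\in X_x$. A uniformly random chamber opposite to $c$ is opposite to $b$ with probability at least $(1-1/q_{\min})^L$. In particular, any two $s$-panels of $X_x$ have a common opposite panel.
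\end{lemma}

\begin{proof}
Produce the chamber by a uniformly random gallery from $c$ whose type is a reduced word for $w_0$. At each step, with conditional probability at least $1-1/q_{\min}$, we do not move onto the projection of $b$ to the current panel. Such a step, of type $r$, replaces the Weyl distance $w$ from $b$ by the longer of $w$ and $wr$. If all steps are of this kind, the final distance dominates $w_0$ in the Bruhat order, so it equals $w_0$.
\end{proof}

\subsection{Further known results}

The first result is the spectral gap behind \cite{GRO} and \cite{O2}, in its $\ell^1$ form.

\begin{proposition}\label{prop:gap}
Let $\phi\geq0$ be a $\Gamma$-invariant function on chambers. Suppose that its support has finite volume, at most $\frac12\vol(\Gamma\backslash X)$. Then $\|\phi\|\leq Cq\sum_{s\in S}\|\phi-T_s\phi\|$.
\end{proposition}

\begin{proof}
In the Hilbert space of invariant functions with $\int_c|f(c)|^2<\infty$, let $V_s$ consist of the functions constant on $s$-panels. The cosine $\varepsilon_{st}$ of the angle between $V_s$ and $V_t$ is at most the second eigenvalue of the random walk on a generalized $m_{st}$-gon with parameters $(a,b)=(q_s,q_t)$. By \cite{FH}, for $m_{st}=2,3,4,6$ the square of this eigenvalue is
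$$0,\qquad\frac a{(a+1)^2},\qquad\frac{a+b}{(a+1)(b+1)},\qquad\frac{a+b+\sqrt{ab}}{(a+1)(b+1)} .$$
For $a,b\geq2$ these are at most $0,\frac29,\frac49,\frac23$. Hence $\varepsilon_{st}\leq\frac{\sqrt8}3\cos(\pi/m_{st})$. The matrix with zero diagonal and entries $\cos(\pi/m_{st})$ has norm $1$, because $W$ is affine. So the matrix $M$ with unit diagonal and entries $-\varepsilon_{st}$ satisfies $M\geq(1-\frac{\sqrt8}3)I$.

Kassabov's theorem \cite[Theorem 5.1]{K} states that if $M$ is positive definite, then $d(f,\bigcap V_s)^2\leq d_f^tM^{-1}d_f$, where $d_f=(d(f,V_s))_s$. Here $\bigcap V_s$ consists of constants. Apply this to the indicator functions of the sets $\{\phi>h\}$ and integrate over $h>0$. We get
$$\|\phi\|\leq C\sum_s\int_c\sum_{\delta(c,c')=s}|\phi(c)-\phi(c')| .$$
On an $s$-panel where $\phi$ has mean $\bar\phi$, we have $\phi-T_s\phi=(1+1/q_s)(\phi-\bar\phi)$. The claim follows.
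\end{proof}

For a vertex $x$ and a chamber at infinity $\xi$, let $\Sec(x,\xi)$ be the closed sector from $x$ to $\xi$. If $x$ is special, the chamber of this sector at $x$ is the \emph{germ} of $\xi$ at $x$. It equals $\pr_x(z)$ for every chamber $z$ of the sector.

\begin{proposition}\label{prop:sector}
If a chamber $z\subset\Sec(x,\xi)$ is at distance at least $C(1+d(x,y))$ from the boundary faces of this sector, then $z\subset\Sec(y,\xi)$.
\end{proposition}

\begin{proof}
Take an apartment containing $\Sec(x,\xi)$, and a gallery of length at most $C(1+d(x,y))$ from one of its chambers at $x$ to a chamber at $y$. At each step, keep the half of the current apartment which is bounded by the wall being crossed and has $\xi$ at infinity. Complete it to an apartment containing the next chamber. Identify successive apartments along the common halves. Then $y$ and all the walls used are within $C(1+d(x,y))$ of $x$. So a sufficiently deep chamber of $\Sec(x,\xi)$ lies in all the halves that were kept, and lies in $\Sec(y,\xi)$.
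\end{proof}

\section{The direction of the source via links}

Fix $\Gamma$, $z$ and $T$ as in Theorem 3.

\begin{definition}\label{def:mu}
Let $\chi$ be the probability measure on $W^0$ with $\chi(w)$ proportional to $e^{-\ell(w)/T}$, extended by zero to $W$. Put $g(b,c)=\chi(w)/q_w$, where $w=\delta(b,c)$, and define
$$\mu_z(x)=g(z,\pr_x(z)),\qquad G(c)=\sum_{\gamma\in\Gamma}g(\gamma z,c).$$
\end{definition}

Thus $\mu_z$ is obtained by drawing $w$ from $\chi$, drawing a uniform chamber at Weyl distance $w$ from $z$, and taking its special vertex. For every invariant set $\mathcal E$ of chambers, unfolding the sum gives
\begin{equation}\label{eq:unfold}
\|G1_{\mathcal E}\|=\mu_z\{x:\pr_x(z)\in\mathcal E\}.
\end{equation}
In particular $\|G\|=1$. The number of $w\in W^0$ of length at most $r\geq1$ is comparable to $r^n$. So the mean length under $\chi$ is at most $CT$, and
\begin{equation}\label{eq:tail}
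\chi\{w:\ell(w)>T^2\}\leq C/T .
\end{equation}

\begin{lemma}\label{lem:stat}
If $\tau=\tau_\lambda$ has length at most $C$, then $T_\tau G\leq CG$ and $\|T_\tau G-G\|\leq C/T$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:trans}(1), $T_\tau G$ is defined like $G$, with the weight $\chi(w)$ moved from $w$ to $w\tau$. Also $\chi(w)=e^{\ell(\tau)/T}\chi(w\tau)$ for $w\in W^0$. Hence $T_\tau G\leq e^{\ell(\tau)/T}G$. Both functions have norm $1$, so $\|T_\tau G-G\|\leq2(e^{\ell(\tau)/T}-1)$.
\end{proof}

For a nonnegative function $\psi$ on a finite set, put $P(\psi)=\sum\psi^2/\sum\psi$, with $P(0)=0$. The function $P$ is homogeneous of degree one. Its partial derivatives lie in $[-1,2]$, so it is $2$-Lipschitz for the $\ell^1$ norm. If $p_j$ are probability vectors, $h_j>0$ and $\bar p=\sum h_jp_j/\sum h_j$, then
\begin{equation}\label{eq:var}
\sum_jP(h_jp_j)-P\Big(\sum_jh_jp_j\Big)=\sum_jh_j\,|p_j-\bar p|_2^2\geq0 .
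\end{equation}

\begin{definition}
Let $m\geq0$ be a function on a link $X_x$. Its \emph{defect} is
$$\Delta(m)=\sum_{s\in S_0}\frac1{q_{sw_0}}\sum_\eta\Big[\sum_\sigma P(m|_\sigma)-P\Big(\sum_\sigma\pi(m|_\sigma)\Big)\Big],$$
where $\eta$ runs over the $s^*$-panels of $X_x$ and $\sigma$ over the panels opposite to $\eta$. Let $A(m)=\sum_c|m(c)-\bar m|$, where $\bar m$ is the mean of $m$. Let $B(m)$ be the minimum, over the edges at $x$, of the mass of the chambers of $X_x$ not containing that edge. For $m=G|_{X_x}$ we write $\Delta(x)$, $A(x)$ and $B(x)$.
\end{definition}

\begin{lemma}\label{lem:sum}
$\int_x\Delta(x)\leq C/T$, where $x$ runs over the special vertices.
\end{lemma}

\begin{proof}
Put $\Phi_s(\phi)=\int_\sigma P(\phi|_\sigma)$, where $\sigma$ runs over the $s$-panels. Suppose that $sv=vs'$ and $\ell(sv)=\ell(v)+1$. By \eqref{eq:swap}, \eqref{eq:par} and \eqref{eq:var},
$$\Phi_s(\phi)-\Phi_{s'}(T_v\phi)=\frac1{q_v}\int_\eta\Big[\sum_\sigma P(\phi|_\sigma)-P\Big(\sum_\sigma\pi(\phi|_\sigma)\Big)\Big]\geq0 .$$
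Taking $v=sw_0$ and grouping the panels $\eta$ by their special vertex, we obtain
$$\int_x\Delta(x)=\sum_{s\in S_0}\big[\Phi_s(G)-\Phi_{s^*}(T_{sw_0}G)\big].$$
For each $s$, fix $\tau_\lambda=(sw_0)v$ as in Lemma \ref{lem:trans}(2). The same inequality, applied to this $v$, gives $\Phi_{s^*}(T_{sw_0}G)\geq\Phi_s(T_{\tau_\lambda}G)$. So the term of $s$ is at most
$$\Phi_s(G)-\Phi_s(T_{\tau_\lambda}G)\leq2\|G-T_{\tau_\lambda}G\|\leq C/T .\qedhere$$
\end{proof}

The next lemma is the local step. It uses that the link is thick, irreducible and of rank at least $2$.

\begin{lemma}\label{lem:link}
Let $m$ be a probability measure on $X_x$, and let $N=|X_x|$. Then
$$\min\{A(m),B(m)\}^2\leq32LN^3\sqrt{\Delta(m)} .$$
\end{lemma}

\begin{proof}
We first prove two facts about perspectivities. Let $s\in S_0$, and let $\sigma,\sigma'$ be the $s$-panels of two chambers $c,c'\in X_x$.

\emph{(i) If $s$ occurs in a reduced word for $\delta(c,c')$, then some panel opposite to both $\sigma$ and $\sigma'$ has $\pi(c)\neq\pi(c')$.}

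It suffices to find $b$ with $\delta(c,b)=w_0$ and $\delta(c',b)=sw_0$, and to take the $s^*$-panel of $b$. By \eqref{eq:reg}, we only need one such triple with the given value of $\delta(c,c')$. Start with opposite chambers $c$ and $b$, and build a gallery from $c$ along the reduced word. Up to the last occurrence of $s$, stay opposite to $b$. At that occurrence, move to distance $sw_0$ from $b$. Afterwards stay at distance $sw_0$. Thickness makes it possible to stay, since every letter shortens $w_0$ and every letter other than $s$ shortens $sw_0$.

\emph{(ii) If $\delta(c,c')=t\in S_0$ with $m_{st}\geq3$, then for all $a\in\sigma\setminus\{c\}$ and $a'\in\sigma'\setminus\{c'\}$, some panel opposite to both $\sigma$ and $\sigma'$ has $\pi(a)=\pi(a')$.}

The word $sts$ is reduced, so $\delta(a,a')=sts$. We need $b$ with $\delta(a,b)=\delta(a',b)=sw_0$. Again one triple suffices. By thickness there is a gallery of type $sts$ whose chambers have distances $sw_0,w_0,w_0,sw_0$ to a given $b$.

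Now let $\beta=B(m)$, which we may assume to be positive. Put
$$\rho=\frac\beta{2N},\qquad h=\frac{\rho^2}{2N},\qquad e=\Big(\frac{2N\Delta(m)}h\Big)^{1/2}=\frac{4N^2\sqrt{\Delta(m)}}\beta .$$
If $e>\rho/(4L)$, then $\beta^2\leq32LN^3\sqrt{\Delta(m)}$ and we are done. So assume $e\leq\rho/(4L)$. Call a panel $\sigma$ \emph{heavy} if $m(\sigma)\geq h$, and write $m_\sigma=m|_\sigma/m(\sigma)$. By \eqref{eq:var}, two heavy $s$-panels opposite to the same panel satisfy
\begin{equation}\label{eq:close}
|\pi(m_\sigma)-\pi(m_{\sigma'})|_\infty\leq e .
\end{equation}

\emph{On every heavy panel $\sigma$, the function $m_\sigma$ is at least $\rho$ at two different chambers.} Let $c_*$ maximize $m$, so that $m(c_*)\geq1/N\geq2\rho$. Fix $s$. By the definition of $\beta$, there is $c'$ with $m(c')\geq2\rho$ such that $s$ occurs in $\delta(c_*,c')$. By (i) and \eqref{eq:close}, the normalized restriction of $m$ to the $s$-panel of $c_*$ is at least $2\rho-e$ at two chambers. By Lemma \ref{lem:opp} and \eqref{eq:close}, the same holds on every heavy $s$-panel with the bound $2\rho-2e\geq\rho$.

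\emph{If $m(\sigma)\geq1/(2N)$, then $m$ oscillates by at most $4e$ on $\sigma$.} Let $s$ be the type of $\sigma$, and choose $t\in S_0$ with $m_{st}\geq3$. Let $c\in\sigma$ satisfy $m_\sigma(c)\geq\rho$. The $t$-panel of $c$ has mass at least $\rho/(2N)\geq h$. So it contains $c'\neq c$ with $m(c')\geq\rho^2/(2N)=h$, and the $s$-panel of $c'$ is heavy. By (ii) and \eqref{eq:close}, $m_\sigma$ oscillates by at most $2e$ on $\sigma\setminus\{c\}$. There are two choices of $c$, and $|\sigma|\geq3$. The claim follows.

Every chamber is joined to $c_*$ by a gallery of length at most $L$, and $4Le\leq\rho\leq1/(2N)$. By induction along such a gallery, $m$ stays above $1/(2N)$ and within $4Le$ of $m(c_*)$. Hence $A(m)\leq4LNe$, that is, $A(m)B(m)\leq16LN^3\sqrt{\Delta(m)}$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Write $\varepsilon$ for any quantity bounded by $q^CT^{-1/4}$. By homogeneity, Lemma \ref{lem:link} gives
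$$\min\{A(x),B(x)\}\leq q^C\,G(X_x)^{3/4}\Delta(x)^{1/4}.$$
Let $U$ be the set of special vertices with $A(x)\leq B(x)$, and let $D$ be the set of the remaining ones. We use the same letters for the sets of chambers containing these vertices. H\"older's inequality and Lemma \ref{lem:sum} give
\begin{equation}\label{eq:dich}
\int_{x\in U}A(x)+\int_{x\in D}B(x)\leq\varepsilon .
\end{equation}
Put $G_U=G1_U$ and $G_D=G1_D$. We shall show that $G_U$ is almost invariant under every $T_s$, and hence small. Let $\tau=\tau_{\theta^\vee}$.

\emph{Step 1: little mass flows from $D$ to $U$.} Let $c\in X_x$ and $c'\in X_{x'}$ satisfy $\delta(c,c')=\tau$. If $b'$ is opposite to $c'$ in $X_{x'}$, then $\delta(c,b')=\tau w_0=w_0\tau^{-1}$ by Lemma \ref{lem:trans}(3). So some $b$ opposite to $c$ in $X_x$ has $\delta(b',b)=\tau$. By Lemma \ref{lem:stat}, $G(b')\leq q^CG(b)$, and likewise $G(c)\leq q^CG(c')$. Averaging over $b'$ gives $T_{w_0}G(c')\leq q^CT_{w_0}G(c)$. Since $G(c')\leq T_{w_0}G(c')+2A(x')$, we get
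$$G(c)\leq q^C\big(T_{w_0}G(c)+A(x')\big).$$
Consider an edge at $x$ which realizes $B(x)$. Either $c$ does not contain it, or no chamber opposite to $c$ does. So either $G(c)\leq B(x)$ or $T_{w_0}G(c)\leq B(x)$. In both cases
$$G(c)\leq q^C\big(B(x)+A(x')\big).$$
Summing over the pairs with $x\in D$ and $x'\in U$, and using \eqref{eq:swap} and \eqref{eq:dich}, we obtain $\|1_UT_\tau G_D\|\leq\varepsilon$.

\emph{Step 2: almost invariance.} By Step 1 and Lemma \ref{lem:stat},
$$\|1_UT_\tau G_U-G_U\|\leq\|T_\tau G-G\|+\|1_UT_\tau G_D\|\leq\varepsilon .$$
Since $\|T_\tau G_U\|=\|G_U\|$, it follows that $\|1_DT_\tau G_U\|\leq\varepsilon$. Hence $\|T_\tau G_U-G_U\|\leq\varepsilon$. For $w\in W_0$, the operator $T_w$ acts within each link and fixes constants. So \eqref{eq:dich} gives $\|T_wG_U-G_U\|\leq\varepsilon$. Finally $T_\tau=T_{s_0}T_{s_\theta}$, and so
$$\|T_{s_0}G_U-G_U\|\leq\|G_U-T_{s_\theta}G_U\|+\|T_\tau G_U-G_U\|\leq\varepsilon .$$

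\emph{Step 3: the spectral gap.} Let $K$ be the set of chambers within gallery distance $T^2$ of $\Gamma z$. Its volume is at most $q^{CT^2}$. This is at most $\frac12\vol(\Gamma\backslash X)$ if the constant in the hypothesis is large enough. By \eqref{eq:tail}, $\|G-G1_K\|\leq C/T$. Proposition \ref{prop:gap}, applied to $G_U1_K$, now gives $\|G_U\|\leq\varepsilon$. As $B(x)\leq G(X_x)$, we conclude from \eqref{eq:dich} that $\int_xB(x)\leq\varepsilon$.

\emph{Step 4: the set $\mathcal E$.} If $B(x)\geq\frac12G(X_x)$, put all of $X_x$ in $\mathcal E$. Otherwise at most one edge of each type realizes $B(x)$. Take the one whose type comes first in a fixed order, and put in $\mathcal E$ the chambers of $X_x$ not containing it. The set $\mathcal E$ is $\Gamma$-invariant and satisfies (1). Moreover $\|G1_{\mathcal E}\|\leq2\int_xB(x)\leq\varepsilon$, which is (2) by \eqref{eq:unfold}.
\end{proof}

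\section{Short loops via convexity}

Write $d_\gamma(p)=d(p,\gamma p)$. This is a convex function of $p$. For each $s\in S_0$, fix a nonzero vector $\nu_s\in E^+$ of the coroot lattice with $\alpha_t(\nu_s)=0$ for all $t\neq s$.

Suppose that $d_\gamma(x)$ is small, and compare the directions from $x$ to $z$ and to $\gamma z$. If they separate completely near $x$, then $x$ is close to a place where the guess of Theorem 3 fails. If they do not, then $d_\gamma$ has stayed small along a long random geodesic. The next two lemmas make this precise.

\begin{lemma}\label{lem:sep}
Let $x$ be special, $k\geq1$, and let $\xi,\xi'$ be chambers at infinity. Let $\iota,\iota'$ be charts with $\iota(E^+)=\Sec(x,\xi)$ and $\iota'(E^+)=\Sec(x,\xi')$. Then one of the following holds.
\begin{enumerate}
\item At some special vertex $y$ with $d(x,y)\leq Ck$, the germs of $\xi$ and $\xi'$ have no common edge at $y$.
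\item $\iota(k\nu_s)=\iota'(k\nu_s)$ for some $s\in S_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (2) fails. The set $Z=\{p\in E^+:\iota(p)=\iota'(p)\}$ is a subcomplex, and $\iota(Z)$ is the intersection of the two sectors.

Suppose that $p\in Z$ and $\alpha_s(p)\geq\alpha_s(k\nu_s)$. Then $0\leq\alpha(k\nu_s)\leq\alpha(p)$ for all $\alpha>0$. So $k\nu_s$ lies in every half-apartment containing $0$ and $p$, and is fixed by every element of $W$ fixing $0$ and $p$. Two apartments meet in an intersection of half-apartments, on which their charts differ by an element of $W$. Hence $k\nu_s\in Z$, contrary to our assumption.

Therefore $Z$ has diameter at most $Ck$. Let $p$ be a vertex of $Z$ maximizing $\sum_s\alpha_s$, and put $v=\iota(p)$. Then $\Sec(v,\xi)$ and $\Sec(v,\xi')$ meet only in $v$. It remains to show that this forces a vertex $y$ as in (1) with $d(v,y)\leq C$.

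Suppose not. Then there are examples $(X_i,v_i,\xi_i,\xi_i')$ of type $W$ with no such $y$ within distance $i$ of $v_i$. Consider the sequences of chambers at bounded distance from $v_i$, modulo a nonprincipal ultrafilter. With the limit Weyl distance they form a building of type $W$, possibly not locally finite. The two sequences of sectors define two sectors in it, which meet only in their base point. So the corresponding chambers at infinity have no common vertex. Take an apartment containing both at infinity, and a special vertex $y$ in it. The two germs at $y$ have no common edge at $y$. By Proposition \ref{prop:sector}, they are the projections to $y$ of two sufficiently deep chambers of the limit sectors. The same description of the germs holds in $X_i$ at the vertices $y_i$ representing $y$, and it involves only finitely many Weyl distances. So for almost all $i$ the germs at $y_i$ have no common edge at $y_i$. Since $d(v_i,y_i)$ is bounded, this is a contradiction.
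\end{proof}

An \emph{$s$-chain} is a sequence of chambers $c_0,c_1,\dots$ with $\delta(c_j,c_{j+1})=\tau_{\nu_s}$. By Lemma \ref{lem:trans}(1), a finite $s$-chain has the form $c_j=\iota(a_0-j\nu_s)$ for some chart $\iota$. So its special vertices $x_j$ are equally spaced on a geodesic. In a \emph{random} $s$-chain, each $c_{j+1}$ is chosen uniformly given the past.

\begin{lemma}\label{lem:escape}
Let $\gamma$ be a type-preserving automorphism of $X$ without fixed points, and let $k,R\geq1$ be integers. For a random $s$-chain from any given chamber,
$$\mathbb P\big(d_\gamma(x_k)\leq R\big)\leq q^{CR-\kappa k}.$$
\end{lemma}

\begin{proof}
Write $\nu=\nu_s$. We need two constants. First, since the root system is irreducible, there is $\beta>0$ such that the angle between any two nonzero vectors of $E^+$ has cosine at least $\beta$. Second, there is $r_0>0$, depending only on $W$, such that any two points at distance less than $r_0$ lie in the open star of one vertex. Distinct vertices of the same type have disjoint open stars, so $d_\gamma\geq r_0$ everywhere. Thus $\gamma$ is hyperbolic, and $d_{\gamma^j}\geq jr_0$ for $j\geq1$ \cite[II.6]{BH}.

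\emph{One step.} Let $p\neq x_j$ be a point. We claim that, given $c_0,\dots,c_j$, with probability at least $(1-1/q_{\min})^L$ the function $d(\cdot,p)$ has slope at least $\beta$ at the start of $[x_j,x_{j+1}]$.

Let $u\in W_0$ satisfy $a_0-\nu\subset uE^+$. The chamber $\pr_{x_j}(c_{j+1})$ is uniform at Weyl distance $u$ from $c_j$, and it contains the first edge of $[x_j,x_{j+1}]$. The element $u^{-1}w_0$ fixes the dominant vector $-w_0\nu$, so a gallery of type $u^{-1}w_0$ from this chamber keeps that edge. Choosing such a gallery at random, we see that the edge lies in a uniformly random chamber opposite to $c_j$. By Lemma \ref{lem:opp}, with the stated probability this chamber is opposite to a fixed chamber containing the direction of $p$. The first variation formula then gives the claim.

\emph{One block.} Choose an integer $k_1$ with $(2k_1-1)\beta|\nu|-|\nu|\geq4$. Choose an integer $R_0\geq(k_1|\nu|)^2+1$, and put
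$$j_0=\lceil R_0/r_0\rceil,\qquad k_0=k_1j_0(R_0+1).$$
Let $g=\gamma$ if $d_\gamma(x_0)\geq R_0$, and let $g=\gamma^{j_0}$ otherwise. In both cases $l=d_g(x_0)\geq R_0>|\nu|$.

Apply the claim to $p=gx_0$ at the first step and to $p=g^{-1}x_0$ at the second. With probability at least $(1-1/q_{\min})^{2L}$ both succeed. In that case, by convexity, the vertex $x=x_{k_1}$ satisfies
$$d(x,gx_0)+d(x,g^{-1}x_0)\geq2l+4 .$$
The CAT(0) quadrilateral inequality for $x_0,x,gx,gx_0$ reads
$$d(x,gx_0)^2+d(x,g^{-1}x_0)^2\leq d_g(x)^2+l^2+2(k_1|\nu|)^2 .$$
Hence $d_g(x)^2\geq l^2+8l-2(k_1|\nu|)^2\geq(l+1)^2$. By convexity, $d_g(x_{k_0})\geq l+j_0(R_0+1)$. Since $d_{\gamma^{j_0}}\leq j_0d_\gamma$, both choices of $g$ give
\begin{equation}\label{eq:gain}
d_\gamma(x_{k_0})\geq d_\gamma(x_0)+1 .
\end{equation}
So \eqref{eq:gain} fails with probability at most $\min\{2L/q_{\min},\,1-4^{-L}\}\leq q^{-\kappa}$.

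\emph{Many blocks.} Cut the chain into blocks of length $k_0$. If $d_\gamma$ increases by at least $1$ on one block, then by convexity it keeps increasing, by at least $1$ on each later block. So $d_\gamma(x_k)\leq R$ forces the first $\lfloor k/k_0\rfloor-R$ blocks to fail. The lemma follows from the Markov property.
\end{proof}

\begin{proof}[Proof of Theorem 1]
An element of $\Gamma$ of infinite order has no fixed point, because stabilizers are finite. Fix a chamber $z$. Let $k\geq R$ be an integer and let $T\geq1$, both to be chosen below. Let $\mathcal E$ be given by Theorem 3.

Draw $x$ from $\mu_z$, and put $w=\delta(z,\pr_x(z))$. Choose a chart with $\iota(a_0)=\pr_x(z)$ and $\iota(w^{-1}a_0)=z$. Let $\xi$ be the chamber at infinity of $\iota(E^+)$, so that $z\subset\Sec(x,\xi)$.

Fix a vector $\lambda$ of the coroot lattice in the interior of $E^+$, depending only on $W$ and far enough from the walls. Call $x$ \emph{deep} if $w\in W^0\tau_{k\lambda}$. By Lemma \ref{lem:trans}(1), $x$ is deep with probability $e^{-\ell(\tau_{k\lambda})/T}\geq1-Ck/T$. For deep $x$ we have $z\subset\iota(k\lambda+E^+)$.

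Suppose that $x$ is deep and that $d_\gamma(x)\leq R$ for some $\gamma\in\Gamma$ of infinite order. Apply Lemma \ref{lem:sep} to $\xi$ and $\xi'=\gamma\xi$.

\emph{Case 1.} The vertices $y$ and $\gamma^{-1}y$ are within $Ck$ of $x$. By Proposition \ref{prop:sector} and the choice of $\lambda$, the germs of $\xi$ and $\gamma\xi$ at $y$ are $\pr_y(z)$ and $\gamma\pr_{\gamma^{-1}y}(z)$. They have no common edge at $y$, so one of them is in $\mathcal E$. As $\mathcal E$ is invariant, some special vertex $y'$ with $d(x,y')\leq Ck$ has $\pr_{y'}(z)\in\mathcal E$.

The quantity $e^{-\ell(w)/T}/q_w$ changes by a factor at most $q^C$ when $w$ is multiplied by a generator. Hence $\mu_z(x)\leq q^{Ck}\mu_z(y')$. Each $y'$ serves at most $q^{Ck}$ vertices $x$. By Theorem 3, this case has probability at most $q^{Ck}T^{-1/4}$.

\emph{Case 2.} The rays $t\mapsto\iota'(t\nu_s)$ and $t\mapsto\gamma\iota(t\nu_s)$ are asymptotic, so the distance between them does not increase. The first ray agrees with $t\mapsto\iota(t\nu_s)$ for $t\leq k$. Hence $d_\gamma(\iota(k\nu_s))\leq R$. So the $s$-chain
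$$c_j=\iota(a_0+(k-j)\nu_s),\qquad0\leq j\leq k,$$
satisfies $d_\gamma(x_0)\leq R$ and $d_\gamma(x_k)\leq R$.

Since $x$ is deep, $w=w'\tau_{\nu_s}^k$ with $w'\in W^0$, and the lengths add. Therefore, conditionally on $w$ and $c_0$, this is a random $s$-chain. At most $q^{CR}$ elements of $\Gamma$ move $x_0$ by at most $R$. By Lemma \ref{lem:escape} and a union bound over these elements and over $s$, this case has probability at most $q^{CR-\kappa k}$.

Altogether,
$$\mu_z\{x\text{ is }R\text{-thin}\}\leq Ck/T+q^{Ck}T^{-1/4}+q^{CR-\kappa k}.$$
Take $k=C_1R$ and then $T=q^{C_2R}$, where $C_1$ and $C_2$ are large integers depending only on $W$. The right side is then at most $q^{-R}\leq\frac12$, and the right side of \eqref{eq:tail} is at most $\frac14$. The hypothesis of Theorem 3 follows from $\vol(\Gamma\backslash X)\geq\exp(q^{CR})$ when $C$ is large. So some special vertex within $C(T^2+1)$ of $z$ is not $R$-thin. This proves (1).

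For (2), let $\phi$ be the indicator function of the chambers whose special vertex is $R$-thin. We have shown that $\sum_w\chi(w)T_{w^{-1}}\phi(z)\leq q^{-R}$ for every chamber $z$. Taking norms gives $\|\phi\|\leq q^{-R}\vol(\Gamma\backslash X)$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $M$ bound the orders of the chamber stabilizers in $\Lambda$, and let $V=\vol(\Lambda\backslash X)$. Choose $R_\Lambda\geq1$ larger than twice the diameter of $\Lambda\backslash X$ and twice the diameter of a chamber, with $q^{R_\Lambda}\geq M\max\{V,1/V\}$. A subgroup $\Gamma$ of index $m\leq\infty$ has $\vol(\Gamma\backslash X)=mV$. So Theorem 1 applies to $\Gamma$ as soon as $m\geq\exp(q^{CR})$, after increasing $C$.

(1) Every point of $X$ is within $R_\Lambda/2$ of an axis of a conjugate of $\gamma$. So all special vertices are $R$-thin for the normal closure of $\gamma$. By Theorem 1(1), its index is less than $\exp(q^{CR})$.

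(2) Let $\Gamma$ be a point stabilizer, and let $c$ be a chamber meeting an axis of $\gamma$. If $\gamma$ fixes the coset $\Gamma g$, then $g\gamma g^{-1}\in\Gamma$, so the special vertex of $gc$ is $R$-thin. The orbit $\Gamma gc$ has volume $1/|\Gamma_{gc}|$ and comes from $|\Lambda_c|/|\Gamma_{gc}|$ cosets. Hence $f$ fixed cosets give thin chambers of volume at least $f/M$. Theorem 1(2) yields $f\leq MVq^{-R}m$.
\end{proof}

\section{Examples}

\subsection{GABs}

Let $Y$ be a connected $3$-colored triangle complex. Suppose that the links of the three colors are finite thick generalized $m_1$-, $m_2$- and $m_3$-gons, where $(m_1,m_2,m_3)$ is $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. By \cite{Tits}, the universal cover of $Y$ is a building of type $\widetilde A_2$, $\widetilde C_2$ or $\widetilde G_2$. So Theorem 1 applies to $\pi_1(Y)$, whether $Y$ is finite or not. This covers the three geometries of \cite[Table 1]{O1}.

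Take Kantor's geometry for the Lyons group \cite{Kantor}, which has type $\widetilde G_2$ and $q=5$. Property (T) for its fundamental group is proved in \cite{O1}. By Theorem 2, adding any one nontrivial relator of translation length $l$ to this group leaves a group of order at most $\exp(5^{Cl+C'})$, where $C'$ depends on the geometry. By Theorem 1, for each $R$ only finitely many connected complexes with the same links have an essential loop of length at most $R$ at every vertex. Each of them has fewer than $\exp(5^{CR})$ triangles.

\subsection{Bruhat--Tits buildings}

Let $G$ be the group of rational points of a simply connected almost simple algebraic group of rank at least $2$ over a non-archimedean local field, of any characteristic. Let $X$ be its building, and let $\Gamma<G$ be discrete, torsion-free and not cocompact. Then for $r\geq q^C$, every ball of radius $r$ in $\Gamma\backslash X$ contains a point of injectivity radius at least $\kappa\log_qr$. This is a quantitative non-archimedean form of the Fr\c{a}czyk--Gelander theorem. Its constants depend neither on $\Gamma$ nor on the field.

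\subsection{Other types}

None of the three assumptions on $X$ can be dropped. In dimension $1$, there are infinite regular bipartite graphs of degree $3$ in which every vertex lies on a $4$-cycle. Products of such graphs are counterexamples of reducible type. Flat cylinders are counterexamples without thickness. We make no claim about the hyperbolic buildings of \cite[Section 5.2]{O1}. Lemma \ref{lem:link} holds for their irreducible links, but Lemma \ref{lem:stat} needs the translations of an affine Weyl group.

\begin{thebibliography}{GMSY2}

\bibitem[A+]{7s} M.~Ab\'ert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault and I.~Samet. On the growth of $L^2$-invariants for sequences of lattices in Lie groups. \emph{Ann. of Math.} 185 (2017).

\bibitem[AB]{AB} P.~Abramenko and K.~S.~Brown. \emph{Buildings: Theory and Applications}. Springer, 2008.

\bibitem[BCL]{BCL} U.~Bader, P.-E.~Caprace and J.~L\'ecureux. On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow. \emph{J. Amer. Math. Soc.} 32 (2019).

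\bibitem[BFL]{BFL} U.~Bader, A.~Furman and J.~L\'ecureux. Normal subgroup theorem for groups acting on $\widetilde A_2$-buildings. Preprint.

\bibitem[B\'S]{BS} W.~Ballmann and J.~\'Swi\c{a}tkowski. On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes. \emph{Geom. Funct. Anal.} 7 (1997).

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem[EK]{EK} M.~Einsiedler and A.~Katok. Invariant measures on $G/\Gamma$ for split simple Lie groups. \emph{Comm. Pure Appl. Math.} 56 (2003).

\bibitem[FH]{FH} W.~Feit and G.~Higman. The nonexistence of certain generalized polygons. \emph{J. Algebra} 1 (1964).

\bibitem[FG]{FG} M.~Fr\c{a}czyk and T.~Gelander. Infinite volume and infinite injectivity radius. \emph{Ann. of Math.} 197 (2023).

\bibitem[GMSY1]{GMSY1} I.~Gekhtman, S.~Machado, O.~Solan and Y.~Yifrach. The structure of almost stationary measures. arXiv:2608.01466.

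\bibitem[GMSY2]{GMSY2} I.~Gekhtman, S.~Machado, O.~Solan and Y.~Yifrach. Applications of almost stationarity I: quantitative growth of injectivity radius and St\"uck--Zimmer theorem. arXiv:2608.01382.

\bibitem[GL]{GL} T.~Gelander and A.~Levit. Invariant random subgroups over non-Archimedean local fields. \emph{Math. Ann.} 372 (2018).

\bibitem[GRO]{GRO} Z.~Grinbaum-Reizes and I.~Oppenheim. Curvature criterion for vanishing of group cohomology. \emph{Groups Geom. Dyn.} 16 (2022).

\bibitem[Kan]{Kantor} W.~M.~Kantor. Some geometries that are almost buildings. \emph{European J. Combin.} 2 (1981).

\bibitem[Kas]{K} M.~Kassabov. Subspace arrangements and property T. \emph{Groups Geom. Dyn.} 5 (2011).

\bibitem[LW]{LW} J.~L\'ecureux and S.~Witzel. The normal subgroup theorem for lattices on two-dimensional Euclidean buildings. arXiv:2605.06163.

\bibitem[Mar]{Mar} G.~A.~Margulis. \emph{Discrete Subgroups of Semisimple Lie Groups}. Springer, 1991.

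\bibitem[NZ]{NZ} A.~Nevo and R.~J.~Zimmer. A structure theorem for actions of semisimple Lie groups. \emph{Ann. of Math.} 156 (2002).

\bibitem[O1]{O1} I.~Oppenheim. Two approaches towards property (T) for groups acting on simplicial complexes. arXiv:1111.1385.

\bibitem[O2]{O2} I.~Oppenheim. Property (T) for groups acting on affine buildings. arXiv:2410.05716.

\bibitem[Par]{Par} J.~Parkinson. Buildings and Hecke algebras. \emph{J. Algebra} 297 (2006).

\bibitem[SZ]{SZ} G.~Stuck and R.~J.~Zimmer. Stabilizers for ergodic actions of higher rank semisimple groups. \emph{Ann. of Math.} 139 (1994).

\bibitem[Tit]{Tits} J.~Tits. A local approach to buildings. In \emph{The Geometric Vein}, Springer, 1981.

\bibitem[VM]{VM} H.~Van Maldeghem. \emph{Generalized Polygons}. Birkh\"auser, 1998.

\bibitem[\.Zuk]{Zuk} A.~\.Zuk. La propri\'et\'e (T) de Kazhdan pour les groupes agissant sur les poly\`edres. \emph{C. R. Acad. Sci. Paris} 323 (1996).

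\end{thebibliography}
\end{document}
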